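\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\lambda}
\newcommand{\tla}{\wt{\lambda}}
\newcommand{\tchi}{\wt{\chi}}
\newcommand{\tpsi}{\wt{\psi}}
\newcommand{\sR}{{}^*\!R}
\newcommand{\cyc}[1]{\langle #1\rangle}

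\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Isaacs-Navarro Conjecture for all finite groups]
{The Isaacs-Navarro Conjecture for all finite groups in characteristic at least 11}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the refinement of the Alperin-McKay Conjecture by congruences between character degrees, proposed by I. M. Isaacs and G. Navarro in 2002, is true for every $p$-block of every finite group when $p\geq 11$. For $p=5$ and $p=7$, we reduce it to an explicit finite list of simple groups. The proof uses the classification of finite simple groups and the recently announced proof of Alperin's Weight Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

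In \cite{IN}, I. M. Isaacs and G. Navarro proposed that the characters of height 0 of a block should match those of its Brauer correspondent not only in number, but also in their degrees modulo $p$. Let $B$ be a $p$-block of a finite group $G$, let $D$ be a defect group of $B$, and let $b$ be the corresponding block of $N_G(D)$. We write $\Irr_0(B)$ for the set of characters of height 0 in $B$ and, for $k$ prime to $p$, we let $M_k(B)$ be the set of $\chi\in\Irr_0(B)$ with $\chi(1)_{p'}\equiv\pm k \pmod p$.

\begin{conjecture}\cite[Conjecture B]{IN}\label{conj}
If $c=[G:N_G(D)]_{p'}$, then $|M_{ck}(B)|=|M_k(b)|$ for all $k$ prime to $p$.
\end{conjecture}

This implies the Alperin-McKay Conjecture $|\Irr_0(B)|=|\Irr_0(b)|$. For $p\leq 3$ it says nothing more, and we assume throughout that $p\geq 5$.

Conjecture \ref{conj} is known for cyclic $D$ and for $p$-solvable and sporadic groups \cite{IN}, for symmetric and alternating groups (P. Fong \cite{Fong}, R. Nath \cite{Nath}), for their covering groups (J.-B. Gramain \cite{Gr}), and for inertial blocks (X. Huang \cite{Hu}). B. Sp\"ath reduced it to a condition on quasi-simple groups \cite{Sp13}, which G. Malle studied for groups of Lie type with abelian Sylow subgroups \cite{Ma14}. Leaving the congruences aside, M. Cabanes and Sp\"ath have proved the McKay Conjecture \cite{CS}, and L. Ruhstorfer has proved the Alperin-McKay Conjecture for the prime 2, and its inductive form in type $A$ for $p\geq5$ \cite{Ru2,Ru1}.

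In this paper, we prove Conjecture \ref{conj} for all finite groups when $p\geq 11$ (Theorem \ref{main}). For $p=5$ and $p=7$, we verify Sp\"ath's condition for all simple groups except some sporadic groups and five small groups of Lie type, which we leave open. Besides published results, we use the blockwise Alperin Weight Conjecture, whose proof appears in the recent preprint \cite{AWC}. It enters only in Lemma \ref{count}, through the following special case.

\begin{theorem}\cite{AWC}\label{awc}
A block of a finite group with abelian defect groups has as many irreducible Brauer characters as its Brauer correspondent.
\end{theorem}

In Section 2, we recall Sp\"ath's condition, and show that the $e$-Harish-Chandra series of a group of Lie type become blocks with abelian defect groups once the ground field and the prime are enlarged. In Section 3, we apply Theorem \ref{awc} to these blocks, and match each series with a set of characters of the normalizer of a Levi subgroup (Theorem \ref{comparison}). Parametrizations of this kind were proposed by D. Rossi \cite{Ro}, and the degree congruences go back to Malle \cite{Ma07}. Section 4 returns to the prime $p$ and locates the characters of height 0, using the methods of Cabanes and M. Enguehard \cite{CE94,CE}. The remaining simple groups are treated in Section 5.

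\section{Quasi-simple groups}

Unless another source is given, the results we use can be found in \cite{Is,Nav} for finite groups and in \cite{CE,GM} for groups of Lie type. For an irreducible character $\chi$ of a group $G$, we put $c(\chi)=|G|/\chi(1)$, and $\bl(\chi)$ is the $p$-block of $\chi$. We identify $p$-blocks with their idempotents over a large field $\Bbbk$ of characteristic $p$, and $\Br$ is the Brauer homomorphism. We write $x\sim y$ if $x/y\in\pm(1+p\Z_p)$. Thus Conjecture \ref{conj} asks for a bijection $\Irr_0(B)\to\Irr_0(b)$ which preserves $c(\chi)$ up to $\sim$.

\subsection{The inductive condition}

Let $G\lhd Y=GY'$, with $C_Y(G)\leq Y'$, and let $M=G\cap Y'$. Let $\chi\in\Irr(G)$ be $Y$-invariant and $\psi\in\Irr(M)$ be $Y'$-invariant. One writes $(Y,G,\chi)\geq_c(Y',M,\psi)$ if there are projective representations $\cP$ of $Y$ and $\cP'$ of $Y'$, associated with $\chi$ and $\psi$, which have the same factor set on $Y'$ and take the same scalar values on $C_Y(G)$. We take factor sets with values in roots of unity.

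If $\mathcal K$ is a $G$-conjugacy class in $Y$, then the sums of $\cP$ over $\mathcal K$ and of $\cP'$ over $\mathcal K\cap Y'$ are scalar. Reducing these scalars defines linear forms $\omega$ and $\omega'$ on $(\Bbbk Y)^G$. Suppose that $B=\bl(\chi)$ has a defect group $D$ with $N_Y(D)\leq Y'$, and that $\bl(\psi)$ is its Brauer correspondent in $M$. If one can arrange that $\omega=\omega'$, then one writes $\geq_b$ instead of $\geq_c$ (see \cite[\S4]{NS}).

Now let $G$ be the universal covering group of a non-abelian simple group, and let $B$ be a block of $G$ with non-central defect group $D$. We call $B$ \emph{good} if the following holds. There is an $\Aut(G)_D$-stable subgroup $M$, depending only on $D$, with $N_G(D)\leq M<G$, and there is an $\Aut(G)_{B,D}$-equivariant bijection $\chi\mapsto\psi$ from $\Irr_0(B)$ to $\Irr_0(B')$, where $B'$ is the Brauer correspondent of $B$ in $M$, such that
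$$c(\chi)\sim c(\psi)\quad\mbox{and}\quad (Y,G,\chi)\geq_b(MN_Y(D),M,\psi)$$
for some finite group $Y\rhd G$ which induces $\Aut(G)_\chi$ on $G$. The choice of $Y$ is immaterial. A simple group is \emph{good} if all these blocks are. This is the inductive Isaacs-Navarro condition of \cite[\S7]{Sp13}, in the language of \cite[\S4]{Sp18}.

\begin{theorem}\cite{Sp13}\label{spath}
If every non-abelian simple group involved in a finite group is good, then Conjecture \ref{conj} holds for all $p$-blocks of that group.
\end{theorem}

To pass from $\geq_c$ to $\geq_b$ we use Dade's group $Y[B]$ (see \cite{Dade}). It consists of the $y\in Y$ such that $(\Bbbk GyB)^G$ contains a unit of $\Bbbk YB$. It is normal in $Y$, contains $GC_Y(G)$, and fixes every character of $B$.

\begin{lemma}\label{delta}
Suppose that $\cP$ and $\cP'$ give $(Y,G,\chi)\geq_c(Y',M,\psi)$, that $N_Y(D)\leq Y'$, and that $\bl(\psi)$ is the Brauer correspondent of $B=\bl(\chi)$.

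(i) There is a $Y$-invariant linear character $\delta$ of $Y[B]/GC_Y(G)$, of $p'$-order, such that $\omega=\delta(y)\omega'$ on $(\Bbbk Gy)^G$ for $y\in Y[B]$. For $y\notin Y[B]$, both forms vanish on $(\Bbbk Gy)^G$.

(ii) Suppose that $G\leq J\lhd Y$, that $Y/JC_Y(G)$ has abelian Sylow subgroups, and that $\delta$ is trivial on $J\cap Y[B]$. Then $(Y,G,\chi)\geq_b(Y',M,\psi)$.
\end{lemma}

\begin{proof}
Grade by $Y/G$. On homogeneous elements, $\omega$ is multiplicative up to the factor set, and so is the form which $\cP'$ defines on $(\Bbbk Y')^M$. The latter kills $\ker\Br_D$, because a homogeneous element has a power in $Z(\Bbbk M)$. Truncation to $Y'$ commutes with $\Br_D$, so $\omega'$ is also multiplicative up to the factor set.

On $Z(\Bbbk G)$, both $\omega$ and $\omega'$ are the central character of $B$. Taking a power of $z\in(\Bbbk Gy)^G$, we see that each of $\omega(z)$ and $\omega'(z)$ is non-zero exactly when $zB$ is a unit. Two such units differ by a factor in $Z(\Bbbk G)$, so $\delta(y)=\omega(z)/\omega'(z)$ defines a homomorphism, which is trivial on $GC_Y(G)$. Conjugation by an element of $Y'$ multiplies $\omega(z)$ and $\omega'(z)$ by the same constant. This gives (i).

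In (ii), $\delta$ is trivial on the intersection of its domain with the derived subgroup of any Sylow subgroup of $Y/GC_Y(G)$. It therefore extends over each Sylow subgroup, and hence to $Y$. We multiply $\cP'$ by this extension.
\end{proof}

If $\Out(G)$ is cyclic and $p\nmid|Z(G)|$, then we may take $Y/G$ cyclic, and $\geq_c$ is automatic. By Lemma \ref{delta} with $J=G$, any equivariant bijection with $c(\chi)\sim c(\psi)$ then shows that $B$ is good.

\subsection{Central extensions}

\begin{lemma}\label{refl}
Let a finite group $\widehat W$ act linearly on a complex vector space $V$, and let $W\lhd\widehat W$ act faithfully as a reflection group.

(i) Consider a central extension of $\widehat W$ by $\C^\times$ in which $w\in W$ and $y\in\widehat W$ have commuting lifts whenever they commute. Then $W$ lifts to a normal subgroup of the extension.

(ii) If $W$ has no component $G(3,3,3)$, then every $\varphi\in\Irr(W)$ extends to the image of $\widehat W_\varphi$ in $\GL(V)$.
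\end{lemma}

\begin{proof}
(i) The classes in $H^2(W,\C^\times)$ which vanish on all abelian subgroups form the unramified Brauer group of $\C(V)^W$ \cite{Bog}. This field is rational, so the extension splits over $W$. For a reflecting hyperplane $H$, the pointwise stabilizer $W_H$ is cyclic, and is centralized by the stabilizer of $H$ in $\widehat W$. By hypothesis, we can thus choose a $\widehat W$-equivariant family of splittings over the groups $W_H$. Restriction is a bijection from the linear characters of $W$ to the $W$-equivariant families of linear characters of the $W_H$ \cite{St}. So our family comes from a unique splitting over $W$, and this splitting is $\widehat W$-invariant.

(ii) If $W$ is irreducible, then $N_{\GL(V)}(W)/W\C^\times$ is cyclic or isomorphic to $S_3$ \cite[\S3]{BMM2}, and so has trivial Schur multiplier. Any extension of $\varphi$ to $W\C^\times$ therefore extends to the stabilizer of $\varphi$. In general, the stabilizer of $\varphi$ in $N_{\GL(V)}(W)$ is a direct product of $\GL(V^W)$ and of wreath products of such stabilizers with symmetric groups, and we let the symmetric groups permute the tensor factors.
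\end{proof}

\begin{lemma}\label{bog}
Let $U$ be a finite group in which each Sylow subgroup has a normal subgroup $R$, with cyclic quotient, which is abelian, dihedral or generalized quaternion. Then a central extension $\widehat U$ of $U$ by $\C^\times$ splits if commuting elements always have commuting lifts.
\end{lemma}

\begin{proof}
We may assume that $U=R\cyc{y}$ has prime power order, and must show that $[\widehat U,\widehat U]\cap\C^\times=1$. If $R$ is abelian, then so is its preimage. Every element of $[\widehat U,\widehat U]$ is then a commutator with a lift of $y$, and the claim follows. (This case is in \cite{Bog}.)

Otherwise, the first case shows that the preimage of $R$ is $R\times\C^\times$. On it, $y$ acts by $r\mapsto r^y\eta(r)$ for some linear character $\eta$ of $R$. Working modulo $R'$ as before, we need $\eta$ to be trivial on the $y$-fixed points of $R/R'$. The group $R/R'$ has order 4, and has a $y$-stable basis $\{r_1R',r_2R'\}$ consisting of conjugacy classes of $R$. If $y$ fixes both classes, then each $r_i$ is centralized by an element of $Ry$, so $\eta=1$. If $y$ swaps them, the same argument applied to $y^2$ gives $\eta(r_1r_2)=1$.
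\end{proof}

\subsection{Extension of the ground field}\label{base}

Let $\bH$ be a connected reductive group over $\mathbb F_q$ with Frobenius map $F$, and let $e\geq1$. Groups of $F$-fixed points are written in ordinary type, so $H=\bH^F$. A Levi subgroup is \emph{$e$-split} if it is the centralizer of a $\Phi_e$-torus. A pair $(\bL,\la)$, with $\bL$ $e$-split and $\la\in\Irr(L)$, is \emph{$e$-cuspidal} if the Lusztig restrictions of $\la$ to all smaller $e$-split Levi subgroups vanish. We then write $\cE(H,(\bL,\la))$ for the set of constituents of $R_L^H\la$.

Choose a prime $m$ which is large in terms of $(\bH,F)$, and congruent to 1 modulo the order of $q^{-1}F$ on the character group of each $F$-stable maximal torus. Put $H_m=\bH^{F^m}$. An $F$-stable Levi subgroup is $e$-split for $F$ if and only if it is so for $F^m$. Also $|H_m|\equiv|H|\pmod m$, so $F$ acts coprimely on $H_m$, with fixed points $H$. For $\chi\in\Irr(H)$, let $\chi_m$ be the $F$-invariant character of $H_m$ whose Glauberman correspondent is $\chi$. We use the same notation for subgroups. The map $\chi\mapsto\chi_m$ commutes with Galois automorphisms, and respects the relation of lying over a character of a normal subgroup.

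The next lemma is close to results in \cite{HT,Ge,Cot}. We prove it by restriction of scalars, a device used in \cite{Di}.

\begin{lemma}\label{glaub}
For an $F$-stable Levi subgroup $\bL$, we have $\cyc{R_L^H\la,\chi}=\pm\cyc{R_{L_m}^{H_m}\la_m,\chi_m}$, where the sign is the product of the Glauberman signs of $\la$ and $\chi$.
\end{lemma}

\begin{proof}
Let $\tau$ be the cyclic shift of the $m$-fold product $\bH^m$. The fixed points of $\tau F$ form a copy of $H_m$, on which $\tau$ generates $\cyc F$. No simple component of $\bH^m$ is $\tau F$-stable, so the Mackey formula holds there \cite{BM}. Thus Lusztig induction from $\bL^m$ does not depend on the parabolic subgroup, coincides with $R_{L_m}^{H_m}$, and has multiplicities bounded independently of $m$.

Let $\mathbf P$ be the parabolic subgroup used for $R_L^H$. Then $\tau$ acts on the Deligne-Lusztig variety $\mathbf Y$ of $\mathbf P^m$, and $\mathbf Y^\tau$ is the variety of $\mathbf P$. For $\gamma\in H\times L$, the Deligne-Lusztig fixed point formula gives, for the Lefschetz numbers,
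$$\mathcal L(\gamma,\mathbf Y^\tau)=\mathcal L(\gamma\tau,\mathbf Y)\equiv\mathcal L(\gamma,\mathbf Y)\pmod m.$$
Modulo $m$, an $F$-invariant character of $H_m\times L_m$ restricts to its Glauberman correspondent times its sign, and the sum over a non-trivial $F$-orbit restricts to 0. So the required equality holds modulo $m$. It holds exactly, since $m$ is large.
\end{proof}

By Zsigmondy's Theorem, there is a prime $\ell$ modulo which $q$ has order $em$. Then $\ell\equiv1\pmod m$, and $q^m$ has order $e$. As $\ell$ is large, the $\ell$-subgroups of $H_m$ are abelian, their centralizers in $\bH$ are $e$-split Levi subgroups for $F^m$, and each of these Levi subgroups is the centralizer of one $\ell$-element.

Let $\sigma$ be a Galois automorphism of order $m$ which fixes all $\ell'$-roots of unity. In a group of order prime to $m$, no non-trivial $\ell$-element is conjugate to its $\sigma$-power. This has two consequences.
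\begin{itemize}
\item[(a)] In such a group, the number of $\sigma$-fixed irreducible characters in an $\ell$-block is its number of irreducible Brauer characters. (Apply Brauer's permutation lemma to the generalized decomposition matrix.)
\item[(b)] The $\sigma$-fixed characters of $H_m$ are those in the Lusztig series of $\ell'$-elements. (These series are $\sigma$-stable, and have fewer than $m$ members.)
\end{itemize}

\begin{proposition}\label{series}
Let $\chi\in\Irr(H)$.

(i) We have $\chi\in\cE(H,(\bL,\la))$ for an $e$-cuspidal pair $(\bL,\la)$, which is unique up to conjugacy. The function $\sR_L^H\chi$ is a non-zero integer multiple, say $k_\chi$, of the $N_H(\bL)$-orbit sum of $\la$. If $\bL'$ is $e$-split and $\sR_{L'}^H\chi\neq0$, then $\bL'$ contains a conjugate of $\bL$.

(ii) The $\ell$-block $\beta$ of $\chi_m$ has defect group $Z(L_m)_\ell$, with centralizer $L_m$ and canonical character $\la_m$. The map $\xi\mapsto\xi_m$ sends $\cE(H,(\bL,\la))$ and $\Irr(N_H(\bL)\mid\la)$ onto the sets of $\sigma$-fixed characters of $\beta$ and of its Brauer correspondent.
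\end{proposition}

\begin{proof}
By Glauberman's Lemma, $\beta$ has an $F$-stable maximal Brauer pair, which is unique up to $H$-conjugacy. Let $\bL$ be the centralizer of its defect group, and let $\la_m$ be its canonical character. The defect group is then $Z(L_m)_\ell$.

Let $\bL'=C_\bH(u)$ be $e$-split, with $u$ an $\ell$-element. By (b), $\chi_m$ and the constituents of $\sR_{L'_m}\chi_m$ lie in $\ell'$-series. The character formula therefore gives
$$\chi_m(ux)=\sR_{L'_m}\chi_m(ux)=\sR_{L'_m}\chi_m(x)$$
for $\ell$-regular $x\in L'_m$. Characters in $\ell'$-series are linearly independent on $\ell$-regular elements \cite[Theorem 14.4]{CE}. By Brauer's Second Main Theorem, every constituent of $\sR_{L'_m}\chi_m$ thus lies in a block which induces $\beta$. Since $\ell$-subgroups are abelian, a maximal Brauer pair of that block is one of $\beta$.

For $\bL'=\bL$, these constituents are conjugates of $\la_m$. Replacing $u$ by its conjugates, we see that they have equal multiplicities. The multiplicity is not zero, as no character of $\beta$ vanishes on a major subsection. Also $N_{H_m}(\bL)=N_H(\bL)L_m$. Lemma \ref{glaub} now gives the assertions about $\sR_L^H\chi$ and $\sR_{L'}^H\chi$. Applied within Levi subgroups, they show that a character $\xi$ is $e$-cuspidal if and only if $\xi_m$ has central $\ell$-defect. So $(\bL,\la)$ is $e$-cuspidal, and any $e$-cuspidal pair below $\chi$ gives a maximal Brauer pair of $\beta$. This proves (i).

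The $\sigma$-fixed characters of $\beta$ lie in one Lusztig series, and those of its Brauer correspondent are the characters above $\la_m$. Both sets are $F$-stable and have fewer than $m$ elements, so $F$ fixes them pointwise. This gives (ii).
\end{proof}

\subsection{Jordan decomposition and character degrees}

From now on, $p\nmid q$ and $e$ is the order of $q$ modulo $p$. In this subsection, $Z(\bH)$ is connected. Let $s\in H^*$ be semisimple, and put $\bC=C_{\bH^*}(s)$.

Let $(\bM,\mu)$ be a unipotent $e$-cuspidal pair of $\bC$, and let $W_\mu=N_C(\bM)_\mu/M$. We use the following facts from \cite[Theorems 3.2 and 5.24, Table 1]{BMM}. The group $W_\mu$ is a reflection group on each $F$-eigenspace of the cocharacters of $Z^\circ(\bM)_{\Phi_e}$, and has no component $G(3,3,3)$. The members of $\cE(C,(\bM,\mu))$ can be labelled $\rho_\varphi$, for $\varphi\in\Irr(W_\mu)$, so that $k_{\rho_\varphi}=\pm\varphi(1)$ and
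$$\rho_\varphi(1)=\pm[C:M]_{q'}\,\mu(1)D_\varphi(q).$$
Here $D_\varphi(x)$ is a rational number times a product of integral powers of $x$ and of cyclotomic polynomials, and its value at primitive $e$-th roots of unity is $\varphi(1)/|W_\mu|$.

Jordan decomposition is a bijection $J_s\colon\cE(H,s)\to\cE(C,1)$, which preserves scalar products with Deligne-Lusztig characters up to a fixed sign. The maps $J_s$ and $\varphi\mapsto\rho_\varphi$ can be chosen equivariant under bijective endomorphisms commuting with $F$, and under multiplication by the linear characters $\hat t$ with $t\in Z(\bH^*)^F$. See \cite[Theorem 7.1]{DM} and \cite[Theorems 3.1 and 3.4, Corollary 3.3]{CS13}.

Let $(\bL,\la)$ be an $e$-cuspidal pair of $\bH$, with $\la\in\cE(L,s)$. Put $\bM=C_{\bL^*}(s)$, $\mu=J_s\la$ and $W=N_H(\bL)_\la/L$. We call the pair \emph{admissible} in two cases:
\begin{itemize}
\item all simple components of $\bM$ have type $A$, $B$, $C$ or $D$;
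\item $\bH$ is simple of type $E_8$, $e\leq2$, and $\bM=\bL^*$ has type $E_6$, with centre of order $\Phi_e^2$.
\end{itemize}

\begin{proposition}\label{jordan}
(i) The character $\mu$ is $e$-cuspidal, $Z^\circ(\bM)_{\Phi_e}=Z^\circ(\bL^*)_{\Phi_e}$, and $W\cong W_\mu$.

(ii) For $\chi\in\cE(H,(\bL,\la))$, we have $c(\chi)\sim c(\la)|W|/k_\chi$.

(iii) If $(\bL,\la)$ is admissible, then there is a bijection $\varphi\mapsto\chi_\varphi$ from $\Irr(W)$ to $\cE(H,(\bL,\la))$, with $k_{\chi_\varphi}=\pm\varphi(1)$. It is equivariant under every composite of the above operations which fixes $(\bL,\la)$.
\end{proposition}

\begin{proof}
Take $\chi\in\cE(H,(\bL,\la))$, and suppose that $J_s\chi$ is the character $\rho_\varphi$ in the series of $(\bM_0,\mu_0)$. If $\bL'$ is $e$-split and $s\in\bL'^*$, then the $\cE(L',s)$-component of $\sR_{L'}^H\chi$ and the Lusztig restriction of $\rho_\varphi$ to $C_{\bL'^*}(s)$ have corresponding uniform projections, up to sign. In particular, one has non-zero degree if and only if the other has.

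Taking $\bL'=\bL$, we may therefore assume that $\bM_0\leq\bM$. Then $C_{\bH^*}(Z^\circ(\bM_0)_{\Phi_e})$ is contained in $\bL^*$. Taking this group as $\bL'^*$, we find from Proposition \ref{series} that it equals $\bL^*$, and so $\bM_0=\bM$. The case $\bH=\bL$ shows that $\mu$ is $e$-cuspidal, and the equivariance of $J_s$ gives $W\cong W_\mu$. This proves (i). Writing $\Sigma$ for orbit sums under $N_C(\bM)$, we also see that
\begin{equation}\label{unif}
k_\chi\Sigma(\mu)\ \mbox{ and }\ \pm\varphi(1)\Sigma(\mu_0)\ \mbox{ have the same uniform projection.}
\end{equation}

Let $\zeta\in\Z_p$ be the root of unity congruent to $q$. For any other root of unity $\xi$, the valuation of $\zeta-\xi$ is at most $1/(p-1)$, which is less than that of $q-\zeta$. Hence $\Phi_d(q)/\Phi_d(\zeta)\in1+p\Z_p$ for $d\neq e$, and $D_\varphi(q)\sim\varphi(1)/|W_{\mu_0}|$. Taking degrees in (\ref{unif}), we obtain
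$$\chi(1)\sim[H:L]_{q'}\,\la(1)k_\chi/|W|.$$
The $q$-part of $[H:L]$ is $q^j$, where $2j$ is the number of roots outside $\bL$. These roots are non-trivial on a $\Phi_e$-torus, so their $F$-orbits have lengths divisible by $e$. Thus $q^j\sim1$, and (ii) follows.

For (iii), suppose first that $\bM$ has classical type. Unipotent characters in different families have orthogonal uniform projections. Within a family, these projections are distinct and have the same norm (see \cite[\S6]{DM} and \cite[Chapter 4]{GM}). As degrees are positive, no two of them are proportional. Moreover, an $N_C(\bM)$-orbit meets each family at most once: this group permutes only components of type $A$, and graph automorphisms move only characters which form a family by themselves. So (\ref{unif}) forces $\mu_0$ to be conjugate to $\mu$. Hence $J_s$ matches the series of $H$ with those of $C$, and we put $\chi_\varphi=J_s^{-1}\rho_\varphi$.

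In the second admissible case, we may assume that $s\neq1$, by \cite{BMM}. The only $e$-cuspidal unipotent characters of $M$ are $\mu$ and $\bar\mu$, and they have the same uniform projection. By (\ref{unif}), each constituent of $R_L^H\la$ is some $J_s^{-1}\rho_\varphi$ or $J_s^{-1}\bar\rho_\varphi$, with multiplicity $k_{\rho_\varphi}$ up to a fixed sign. The group $\bC$ has type $E_6$, $E_6A_1$, $E_6A_2$, $E_7$ or $E_7A_1$, so the $\rho_\varphi$ lie in distinct families. Comparing the uniform projections of $R_L^H\la$ and $R_M^C\mu$, we see that exactly one of these two characters occurs for each $\varphi$. We call it $\chi_\varphi$.
\end{proof}

\section{Comparison Theorem}

Let $\bG$ be simple and simply connected, with $G$ quasi-simple. Take the usual regular embedding $\bG\leq\wt\bG$, with $\wt\bG=\GL_n$ in type $A$, and otherwise $\wt\bG=\bG$ if $Z(\bG)=1$. Let $E$ be the group of field and graph automorphisms, so that $\wt G\rtimes E$ induces $\Aut(G)$, with kernel $Z(\wt G)$. The group $E$ is cyclic, or is the direct product of a cyclic group with a group of graph automorphisms, which has order 2, or is $S_3$ in type $D_4$. By a theorem of Lusztig, restriction from $\wt G$ to $G$ is multiplicity-free.

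For a Levi subgroup $\bL$ of $\bG$, we put $\wt\bL=\bL Z(\wt\bG)$, $N=N_G(\bL)$ and $\wt N=N_{\wt G}(\bL)=N\wt L$. By Proposition \ref{series}(ii), if $\tchi\in\cE(\wt G,(\wt\bL,\tla))$, then the constituents of $\tchi_G$ lie in series $\cE(G,(\bL,\la))$ with $\la$ below $\tla$. We call $\la$ \emph{admissible} if $(\wt\bL,\tla)$ is.

\subsection{Preliminaries: commuting pairs of automorphisms}\label{prelim}

We first turn multiplication by $\Lin=\Irr(\wt G/G)$ into a group of automorphisms. Let $\Theta\leq\C^\times$ have order $[\wt G:G]$, let $\nu\in\Lin$ act on $\wt G\times\Theta$ by $(g,z)\mapsto(g,z\nu(g))$, and put
$$\GG=(\wt G\times\Theta)\rtimes(\Lin\rtimes E).$$
Characters of subgroups of $\wt G$ are always extended to $\Theta$ by the inclusion $\Theta\to\C^\times$.

Fix an admissible pair $(\wt\bL,\tla)$, with group $W=\wt N_{\tla}/\wt L$, and fix $\la$ below $\tla$. Let $G_1$ be the stabilizer in $\wt G$ of the $G$-class of $(\bL,\la)$, and put
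$$X=G_1\times\Theta,\qquad X'=N_X(\bL).$$
Each character in $\cE(\wt G,(\wt\bL,\tla))$ is induced from a unique character of $G_1$ lying over $\cE(G,(\bL,\la))$. We obtain in this way a set $S\subset\Irr(X)$. Similarly, $\Irr(\wt N\mid\tla)$ gives a set $S'\subset\Irr(X')$ of characters lying over $\la$. All members of $S\cup S'$ lie over the same character of $Z(X)$.

Let $I$ be the stabilizer of $(\wt\bL,\tla)$ in $\GG$. Let $\Gamma$ be the subgroup of $N_\GG(\bL)$ which stabilizes the $N$-orbits of $\tla$ and of $\la$. Then $\Gamma$ acts on $S$ and $S'$, and we have $\Gamma=N(\Gamma\cap I)$ and $I=\wt L(\Gamma\cap I)$. The centralizer of $X$ in $\GG$ is $Z(X)\Irr(\wt G/G_1)$. It is contained in $I$, because $\tla$ is induced from $\wt L\cap G_1$.

Suppose that $a,b\in\Gamma$, and that $[a,b]$ acts on $X$ as an element $n\in X'$ does. Let $\theta\in S\cup S'$ be fixed by $a$ and $b$, and afforded by $\rho$. If matrices $P_a$ and $P_b$ implement $a$ and $b$ on $\rho$, then
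$$[P_a,P_b]=\cyc{a,b}_\theta\,\rho(n)$$
for a root of unity $\cyc{a,b}_\theta$. For all other $\theta$, we put $\cyc{a,b}_\theta=0$.

\begin{lemma}\label{count}
We have $\sum_{\theta\in S}\cyc{a,b}_\theta=\sum_{\theta\in S'}\cyc{a,b}_\theta$.
\end{lemma}

\begin{proof}
Choose $m$ and $\ell$ as in Section \ref{base}, with $m>|\GG|^6$. The group $\GG$ acts on $\wt G_m\times\Theta$, commuting with $F$. Indeed, the field and graph automorphisms of $\wt G_m$ form $E\times\cyc F$, and each $\nu\in\Lin$ has a unique $F$-invariant extension to $\wt G_m/G_m$. Let $X_m$ be the stabilizer in $\wt G_m\times\Theta$ of the $\ell$-block of $G_m$ attached to $(\bL,\la)$, and let $X'_m=N_{X_m}(\bL)$. Then $(\wt G_m\times\Theta)/X_m=\wt G/G_1$, so $[a,b]$ still acts as $n$ on $X_m$. By Proposition \ref{series}(ii) and the Fong-Reynolds correspondence, $\theta\mapsto\theta_m$ maps $S$ and $S'$ onto the sets of $\sigma$-fixed characters of an $\ell$-block $\beta$ of $X_m$ and of its Brauer correspondent in $X_m'$.

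This map preserves $\cyc{a,b}_\theta$. To see this, consider the multiplicity space of $\theta$ in the restriction of $\theta_m$. Both $a$ and $b$ act on it, and their commutator is the quotient $z$ of the two scalars. The canonical extension of $\theta_m$ gives an action of $F$, which commutes with $a$ and $b$ by coprimality, and has trace $\pm1$. So $F$ has two eigenspaces whose dimensions differ by 1. Taking determinants on them, we get $z=1$.

Put $t=|\GG|^2$. Form the extension of $X_m$ by $\Z^2$ whose generators $a$ and $b$ act as given and satisfy $[a,b]=n$. The $|\GG|$-th powers of the generators centralize $X_m$, and their commutators with $a$ and $b$ lie in $Z(X)$. So $a^t$ and $b^t$ are central. Factoring them out, we obtain an extension $\widehat X$ of $X_m$ by $Q=(\Z/t\Z)^2$. Each $\theta_m$ defines an alternating bicharacter $\cyc{\ ,\ }_\theta$ on its stabilizer in $Q$, which we extend by zero. Put
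$$f(x,y)=\sum_{\theta\in S}\cyc{x,y}_\theta-\sum_{\theta\in S'}\cyc{x,y}_\theta\qquad(x,y\in Q).$$

Let $R\leq Q$, with preimage $\widehat X_R$. By Clifford theory, the number of irreducible characters of $\widehat X_R$ above the $\theta_m$ with $\theta\in S$ is
$$\frac1{|R|}\sum_{x,y\in R}\ \sum_{\theta\in S}\cyc{x,y}_\theta.$$
Since $|R|<m$, these are exactly the $\sigma$-fixed characters in the blocks covering $\beta$. The same holds for $S'$ and the normalizer of $\bL$. These blocks have abelian defect groups. By (a), Theorem \ref{awc} and the Harris-Kn\"orr correspondence, the two numbers are equal.

The argument applies equally to the fibre product of $\widehat X$ with a central extension of $Q$ by $\Z/t\Z$, above any character of $\Z/t\Z$. Hence
$$\sum_{x,y\in R}\xi^{\det(x,y)}f(x,y)=0$$
for all $R\leq Q$ and all $t$-th roots of unity $\xi$. By M\"obius inversion on $R$ and Fourier inversion on $\xi$, the sum of $f$ over the bases of $Q$ of determinant 1 is zero. On these bases, $f$ has the constant value $f(a,b)$.
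\end{proof}

\begin{lemma}\label{phases}
The character $\tla$ has an $I$-invariant extension $\Lambda$ to $\wt N_{\tla}$. For $\varphi\in\Irr(W)$, let $\tchi_\varphi$ be as in Proposition \ref{jordan}, put $\tpsi_\varphi=(\Lambda\varphi)^{\wt N}$, and let $\theta_\varphi\in S$ and $\theta'_\varphi\in S'$ induce $\tchi_\varphi$ and $\tpsi_\varphi$. Then $\theta_\varphi\mapsto\theta'_\varphi$ is a $\Gamma$-equivariant bijection, and $\cyc{a,b}_{\theta_\varphi}=\cyc{a,b}_{\theta'_\varphi}$ for all $a$, $b$ and $n$ as above.
\end{lemma}

\begin{proof}
The group $\widehat W=I/(\wt L\times\Theta)$ acts on $\Omega_1(Z(L_m)_\ell)$. It has order prime to $\ell$, so this action lifts to a complex vector space $V$. By Proposition \ref{jordan}(i), $W$ acts on $V$ as a reflection group to which Lemma \ref{refl} applies.

The character $\tla$ defines a central extension of $\widehat W$ by $\C^\times$. Let $a\in\Gamma\cap I$. By Proposition \ref{jordan}(iii), the number of fixed points of $a$ on $S$ is its number of fixed points on $\Irr(W)$. This is the number of $W$-classes in the coset $Wa$ of $\widehat W$. On $S'$, the number of fixed points is the number of those classes whose elements $y$ have lifts commuting with the lifts of $C_W(y)$. The two numbers agree, by Lemma \ref{count} with $b=n=1$. So the hypothesis of Lemma \ref{refl}(i) holds, and we obtain $\Lambda$. The bijection is then equivariant.

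For the last assertion, we may multiply $a$ and $b$ by elements of $N$, changing $n$ accordingly, and so assume that $a,b,n\in I$. Let $V_1$ be the part of the module of $\Lambda$ which lies over the $N$-orbit of $\la$. Then $\theta'_\varphi$ is induced from the module $V_1\otimes\varphi$ of $X'\cap I$. Suppose that $a$ and $b$ fix $\varphi$. By Lemma \ref{refl}(ii), they act on the module of $\varphi$ with commutator $\varphi(n)$, since $[a,b]$ and $n$ have the same image in $\GL(V)$. So $\cyc{a,b}_{\theta'_\varphi}$ is a root of unity $z$ which depends only on $V_1$, and not on $\varphi$.

If $a$ and $b$ fix exactly $j$ characters $\varphi$, then Lemma \ref{count} says that the $j$ roots of unity $\cyc{a,b}_{\theta_\varphi}$ have sum $jz$. Each of them is therefore equal to $z$.
\end{proof}

\subsection{Comparison Theorem}

We now descend to $G$, in the spirit of Sp\"ath's criterion \cite[Theorem 2.12]{Sp12}.

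\begin{theorem}\label{comparison}
Let $\bL$ be an $e$-split Levi subgroup of $\bG$. There is an $N_{\wt GE}(\bL)$-equivariant family of bijections
$$\Omega\colon\cE(G,(\bL,\la))\longrightarrow\Irr(N\mid\la),$$
for $\la$ admissible, with the following properties. Let $\psi=\Omega(\chi)$.

(i) We have $c(\chi)\sim c(\psi)$.

(ii) There is a group $Y\leq\GG$, with $\wt G_\chi\lhd Y$, which induces $\Aut(G)_\chi$ and satisfies $(Y,G,\chi)\geq_c(N_Y(\bL),N,\psi)$. The projective representations restrict to ordinary representations of $\wt G_\chi$ and $\wt N_\psi$. These induce characters $\tchi\in\cE(\wt G,(\wt\bL,\tla))$ and $\tpsi\in\Irr(\wt N\mid\tla)$, for the same $\tla$.
\end{theorem}

\begin{proof}
Keep the notation of Section \ref{prelim}, and fix $\varphi$. Write $\tchi$, $\tpsi$, $\theta$ and $\theta'$ for the characters with label $\varphi$. Consider the pairs of matrices which implement the same element of $\Gamma_\theta/C_\GG(X)$ on $\theta$ and on $\theta'$. Take them modulo common scalars and modulo the pairs coming from $X'$. They form a central extension by $\C^\times$ of
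$$U=\Gamma_\theta/X'C_\GG(X).$$
By Lemma \ref{phases}, commuting elements of $U$ have commuting lifts.

The group $U$ has the abelian normal subgroup $U_0=\Lin_{\tchi}/\Irr(\wt G/G_1)$, and $U/U_0$ embeds in $E$. Here $U_0$ is a section of $\Irr(\wt G/GZ(\wt G))$. In type $A$ it is cyclic and inverted by the graph automorphism, and in the other types it has order at most 4. The Sylow subgroups of $U$ of odd order are thus abelian-by-cyclic. If a Sylow 2-subgroup is not, then its image in $E$ contains a graph involution $\gamma$, with cyclic quotient. The preimage of $\cyc\gamma$ in that Sylow subgroup is dihedral or generalized quaternion. By Lemma \ref{bog}, our extension splits. Hence $\theta$ and $\theta'$ have associated projective representations $\cP$ of $X\Gamma_\theta$ and $\cP'$ of $\Gamma_\theta$, with the same factor set and the same scalars on $C_\GG(X)$.

As $\nu$ runs through representatives of $U_0$, the $\cP(\nu)$ form a basis of the algebra of $G$-endomorphisms of the module of $\theta$. Likewise, the $\cP'(\nu)$ form a basis of the $N$-endomorphisms of the module of $\theta'$. So $\cP(\nu)\mapsto\cP'(\nu)$ is a $\Gamma_\theta$-equivariant isomorphism of algebras. These algebras are commutative, since $\tchi_G$ is multiplicity-free. The images of two corresponding primitive idempotents afford characters $\chi\in\cE(G,(\bL,\la))$ and $\psi\in\Irr(N\mid\la)$, which have the same stabilizer $Y'$ in $\Gamma_\theta$. Put $Y=GY'$. On these images, $\cP$ and $\cP'$ have the same factor set, and take the same scalar values on $C_Y(G)=Z(X)\Lin_{\tchi}$.

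Let $y\in N_{\wt GE}(\bL)$ fix $\chi$ or $\psi$. Then $y$ stabilizes the $N$-orbit of $\la$, and multiplies $\tchi$ or $\tpsi$ respectively by an element of $\Lin$. So $y\nu\in Y'$ for some $\nu\in\Lin$. Thus $\chi$ and $\psi$ have the same stabilizer in $N_{\wt GE}(\bL)$, and $Y$ induces $\Aut(G)_\chi$. This gives (ii) for the pair $(\chi,\psi)$. By Proposition \ref{jordan},
$$c(\tchi)\sim c(\tla)|W|/\varphi(1)=c(\tpsi).$$
Also $\tchi(1)/\chi(1)=|\Lin_{\tchi}|=\tpsi(1)/\psi(1)$, and (i) follows.

Finally, let $\tla$ run through representatives of the $N_\GG(\bL)$-orbits, and $\varphi$ through representatives of the $I$-orbits. Then $\chi$ and $\psi$ run through representatives of the $N_{\wt GE}(\bL)$-orbits on the two sides. We put $\Omega(\chi)=\psi$, and extend equivariantly.
\end{proof}

\section{Blocks in non-defining characteristic}

We keep the notation of Section 3. Since $p\geq5$, the prime $p$ is good for $\bG$ and its Levi subgroups, except that 5 is bad for $E_8$ itself. If $p$ divides $|Z(G)|$, then $\wt G=\GL_n(\varepsilon q)$, with $\varepsilon=\pm1$ and $p\mid q-\varepsilon$. As usual, $\GL_n(-q)$ denotes the unitary group.

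\subsection{Characters of height 0}

The centralizer of a $p$-subgroup of a torus has a $p$-group of components, so its $p$-regular elements lie in its identity component. The following lemma is a variant of \cite[Theorem 21.7]{CE}.

\begin{lemma}\label{brauer}
Let $\bK$ be an $F$-stable Levi subgroup of a connected reductive group $\bH$, and put $A=Z(\bK)^F_p$. Suppose that $\bK=C^\circ_\bH(A)$, that $p$ is good for $\bK$, and that $p\nmid|(Z(\bK)/Z^\circ(\bK))^F|$. Let $f$ be a class function in a block $B$ of $H$, and let $b$ be a block of $K$. If $b\,\sR_K^Hf$ is non-zero at some $p$-regular element, then $\Br_A(B)b\neq0$.
\end{lemma}

\begin{proof}
We use induction on $\dim\bH$, and may assume that $\bK\neq\bH$. Let $d$ denote truncation to $p$-regular elements, which commutes with Lusztig induction. The characters of $K$ in $p'$-series form a basic set \cite[Theorem 14.4]{CE}. So one of them, say $\xi\in\Irr(b)$, satisfies $0\neq\cyc{\sR_K^Hf,d\xi}=\cyc{f,dR_K^H\xi}$. Hence $R_K^H\xi$ has a constituent $\chi$ in $B$. Now $b\,\sR_K^H\chi$ is a non-zero combination of characters in $p'$-series. It is therefore constant on the cosets of $A$, and non-zero at some $p$-regular element.

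Take $u\in A$ not central in $\bH$, let $\bC=C_\bH^\circ(u)$, and put $f'(x)=\chi(ux)$ for $p$-regular $x\in C$, and $f'(x)=0$ otherwise. Then $\sR_K^Cf'(x)=\sR_K^H\chi(ux)$ for $p$-regular $x\in K$ \cite[Theorem 21.4]{CE}. By the Second Main Theorem, $f'$ lies in $\Br_{\cyc u}(B)$. We apply the induction hypothesis to its block components.
\end{proof}

Let $\wt\bH$ be an $e$-split Levi subgroup of $\wt\bG$, and put $H=\wt H\cap G$. Let $(\wt\bL,\tla)$ be an $e$-cuspidal pair of $\wt\bH$, with $s$, $\bM$, $\mu$ and $W$ as in Proposition \ref{jordan}. Let $\wt\bK\leq\wt\bL$ be dual to the centralizer of the product of the tori $Z^\circ(\bM)_{\Phi_{ep^i}}$, $i\geq0$. This centralizer contains $\bM$, so $\tla=\pm R_{\wt K}^{\wt L}\kappa$ for a unique $\kappa\in\cE(\wt K,s)$. The pair $(\wt\bK,\kappa)$ is determined up to $\wt L$-conjugacy, and $N_{\wt H}(\wt\bK)_\kappa/\wt K\cong W$. Put
$$\bK=\wt\bK\cap\bG,\qquad\wt A=Z(\wt\bK)^F_p,\qquad A=\wt A\cap G,\qquad\bS=Z^\circ(\bL)_{\Phi_e}=Z^\circ(\bK)_{\Phi_e}.$$
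Then $|\wt A|=|Z^\circ(\bM)^F|_p$.

If $x\in\wt N$ acts on $\bS$ with order $p$, then
\begin{equation}\label{quad}
[\Omega_1(\bS^F_p),x,x]\neq1.
\end{equation}
Indeed, $\Omega_1(\bS^F_p)$ is the reduction modulo $p$ of an $F$-eigenlattice of the $p$-adic cocharacters of $\bS$, and $x$ acts non-trivially on this lattice. The lattice thus has a non-zero pure sublattice killed by $\Phi_p(x)$, and $(x-1)^{p-2}$ is non-zero modulo $p$.

If $p\mid|Z(G)|$, then $\bM$ is a maximal torus, and
\begin{equation}\label{typeA}
\wt L=\prod_{i=1}^k\GL_{n_ip^{a_i}}(\varepsilon q),\qquad\wt K=\prod_{i=1}^k\GL_{n_i}\bigl((\varepsilon q)^{p^{a_i}}\bigr),\qquad\wt A=\prod_{i=1}^kZ_i.
\end{equation}
Here $p\nmid n_i$, each $Z_i$ is cyclic, and the determinant maps each $Z_i$ onto $(\wt G/G)_p$. In all cases, therefore, $p$ does not divide $|(Z(\bK)/Z^\circ(\bK))^F|$.

We call the pair \emph{exceptional} if $p=5$, $\wt\bH$ has type $E_8$, and either $\bM=\wt\bH^*$ or $|\wt A|\leq5$. For a pair which is not exceptional, we have
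\begin{equation}\label{tame}
c(\tla)_p=c(\kappa)_p=|\wt A|\qquad\mbox{and}\qquad C^\circ_{\wt\bH}(\wt A)=\wt\bK.
\end{equation}
The first statement holds because $c(\mu)_p=|Z^\circ(\bM)^F|_p$ \cite[Theorem 4.4]{CE94}. For the second, $C^\circ_{\wt\bH}(\wt A)$ is a Levi subgroup: the only other possibility has type $A_4A_4$ in $E_8$, and its centre has order 5. The centre of this Levi subgroup is a subtorus of $Z(\wt\bK)$ containing $\wt A$. So it contains every $\Phi_{ep^i}$-subtorus of $Z(\wt\bK)$, which gives the equality.

By (\ref{tame}), the block $b_\kappa=\bl(\kappa)$ has central defect group $\wt A$, and so has $|\wt A|$ characters. One of them lies in a $p'$-series \cite[Theorem 9.12]{CE}, and its twists by the $\hat t$, for $t\in Z(\wt\bK^*)^F_p$, are distinct. They therefore exhaust $\Irr(b_\kappa)$.

\begin{lemma}\label{blocks}
Suppose that $(\wt\bL,\tla)$ is not exceptional, and let $\tchi\in\cE(\wt H,(\wt\bL,\tla))$.

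(i) We have $\Br_{\wt A}(\bl(\tchi))b_\kappa\neq0$.

(ii) Suppose that $\wt\bH=\wt\bG$ and $C^\circ_\bG(A)=\bK$. Then a unique block of $\wt N$ covers $\bl(\tla)$, and it induces $\bl(\tchi)$. If $\la$ lies below $\tla$, then a unique block of $N$ covers $\bl(\la)$, and it induces $\bl(\chi)$ for every $\chi\in\cE(G,(\bL,\la))$.
\end{lemma}

\begin{proof}
We have $\sR_{\wt K}^{\wt H}\tchi=k_{\tchi}\sum\sR_{\wt K}^{\wt L}\tla'$, where $\tla'$ runs through the conjugates of $\tla$. Suppose that $\kappa\hat t$, with $t\in Z(\wt\bK^*)^F$, occurs in one of the terms. Then $C_{\wt\bL^*}(st)$ contains $\bM$ and has the same dimension, so it equals $\bM$. The multiplicity is then the sign $\varepsilon_{\bK}\varepsilon_{\bL}$. So all constituents $\kappa\hat t$ of $\sR_{\wt K}^{\wt H}\tchi$ have the same sign, and $\kappa$ is one of them. Hence $b_\kappa\sR_{\wt K}^{\wt H}\tchi$ has non-zero degree, and Lemma \ref{brauer} gives (i).

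For (ii), we may twist by $\Lin$ and assume that $\chi$ lies below $\tchi$. Let $b_0$ be the sum of the blocks of $K$ covered by $b_\kappa$. Every character of $\wt K$ above $b_0$ has the form $\kappa\hat t$, and the constituents of $\tchi_G$ are $\wt K$-conjugate. So $b_0\sR_K^G\chi$ has non-zero degree. The same is then true of $b\,\sR_K^G\chi$ and $b\,\sR_K^L\la'$, for some block $b$ of $K$ and some $N$-conjugate $\la'$ of $\la$. By Lemma \ref{brauer}, $b$ occurs in both $\Br_A(\bl(\chi))$ and $\Br_A(\bl(\la'))$.

Now $C_G(A)\leq N$, and the $p$-regular elements of $C_G(A)$ lie in $L$. So the central character of a block of $N$ covering $\bl(\la')$ vanishes on the $p$-regular classes outside $L$, and this block is unique. It and $\bl(\chi)$ are both induced by the block of $C_G(A)$ which covers $b$. This proves the assertion for $G$. For $\wt G$, we argue in the same way, using (i) for $\tchi$ and for $\tla$.
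\end{proof}

\begin{proposition}\label{height}
Let $\tchi\in\cE(\wt H,(\wt\bL,\tla))$ lie over a character of $H$ of height 0. If $p=5$ and $\wt\bH$ has type $E_8$, suppose that $\bl(\tchi)$ has non-cyclic defect groups. Then $(\wt\bL,\tla)$ is not exceptional. A defect group $\wt D$ of the block of $N_{\wt H}(\wt A)$ covering $b_\kappa$ is a defect group of $\bl(\tchi)$. The group $\wt D/\wt A$ acts faithfully on $\bS$, and $\wt A$ is the unique maximal normal abelian subgroup of $\wt D$.
\end{proposition}

\begin{proof}
By Proposition \ref{jordan}(ii), we have $c(\tchi)_p\leq c(\tla)_p|W|_p$. Suppose that the pair is exceptional. If $\bM$ has type $E_8$, then $\tchi$ is unipotent and $e$-cuspidal. Such a character has degree divisible by 5, and either has defect 0 or lies in the principal block \cite[\S3.2]{En}. This contradicts our hypotheses. Otherwise $c(\tla)_5=|\wt A|\leq5$, and $5\nmid|W|$ by (\ref{quad}). So the defect groups have order at most 5, again a contradiction.

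We have $N_{\wt H}(\wt A)=N_{\wt H}(\wt\bK)$, and $C_{\wt H}(\wt A)/\wt K$ is a $p$-group. So a unique block of $N_{\wt H}(\wt A)$ covers $b_\kappa$, and it induces $\bl(\tchi)$ by Lemma \ref{blocks}. We have $\wt D\cap\wt K=\wt A$, and we may take $\wt D/\wt A$ to be a Sylow $p$-subgroup of the stabilizer $T$ of $b_\kappa$ in $N_{\wt H}(\wt\bK)/\wt K$. Note that $W\leq T$. Let $p^d\geq|\wt D|$ be the order of a defect group of $\bl(\tchi)$.

If $p\nmid|Z(G)|$, then $H\times Z(\wt G)_p$ has $p'$-index in $\wt H$, and $\tchi$ has height 0. Thus $p^d\leq|\wt A||W|_p\leq|\wt D|$. So equality holds, and $\wt D/\wt A$ is conjugate into $W$, which acts faithfully on $\bS$.

If $p\mid|Z(G)|$, then $\wt A$ covers $(\wt H/H)_p$, and the hypothesis on the height gives $p^d=c(\tchi)_p|\Lin_{\tchi}|_p$. A non-trivial $p$-element of $\Lin_{\tchi}$ sends $\kappa$ to a conjugate of $\kappa$ in $b_\kappa$, which differs from $\kappa$ on $\wt A$. So $|W||\Lin_{\tchi}|_p$ divides $|T|$, and again $p^d=|\wt D|$. Centralizers in $\GL_n$ are connected, so $\wt A$ is self-centralizing in $\wt D$. By \cite{FS}, $\wt D$ is a direct product of wreath products of cyclic groups, acting on summands of the natural module, with $p$-groups permuting these summands. The base group is the unique maximal normal abelian subgroup of $\wt D$, so it is $\wt A$. Thus $\wt D/\wt A$ permutes the factors in (\ref{typeA}) faithfully, and acts faithfully on $\bS$.

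In both cases, the last assertion follows from (\ref{quad}), since an element $x$ of a normal abelian subgroup satisfies $[\wt A,x,x]=1$.
\end{proof}

\subsection{The Isaacs-Navarro condition}

\begin{theorem}\label{lie}
Suppose that $G$ is the universal covering group of $G/Z(G)$. Then every $p$-block $B$ of $G$ with non-cyclic defect groups is good.
\end{theorem}

\begin{proof}
Take $\chi\in\Irr_0(B)$ and $\tchi\in\Irr(\wt G\mid\chi)$. Let $(\bL,\la)$ and $(\wt\bL,\tla)$ be their $e$-cuspidal pairs, with $\la$ below $\tla$. Apply Proposition \ref{height} with $\wt\bH=\wt\bG$. Then $D=\wt D\cap G$ is $\wt G$-conjugate to a defect group of $B$. By (\ref{quad}), $A$ is the unique maximal normal abelian subgroup of $D$, and $A$ is not cyclic.

We claim that $C^\circ_\bG(A)=\bK$. If $p\nmid|Z(G)|$, this follows from $\wt A=A\times Z(\wt G)_p$. Otherwise $k\geq2$ in (\ref{typeA}). If $k\geq3$, then $A$ projects onto every $Z_i\times Z_j$. If $k=2$, then $A$ projects onto each $Z_i$ and contains $\Omega_1(\wt A)$. In either case, a root which is trivial on $A$ is trivial on $\wt A$, and the claim follows. So $D$ determines $\bK$, and hence $\bL=C_\bG(\bS)$. In particular, $N$ contains $N_G(D)$ and is $\Aut(G)_D$-stable.

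\smallskip
We first suppose that $\bL=\bG$. Then $D=A$, $p\nmid|Z(G)|$, and $\bK$ is a proper Levi subgroup which lies in no proper $e$-split one. By \cite[Theorem 22.2]{CE}, this forces $p=5$ and type $E_8$. As $A$ is not cyclic, $\bK$ is a maximal torus of order $\Phi_{5e}^2$, with $e\leq2$. The group $N_G(D)/K$ is the reflection group $G_{16}$, whose reflections have order 5. The stabilizer of $b_\kappa$ in it is a $5'$-group, since $D=A$. It is also generated by reflections, being the relative Weyl group of a Sylow torus in the centralizer of $s_{5'}$. So it is trivial.

By Lemma \ref{brauer} and Proposition \ref{height}, $\Irr_0(B)$ now consists of the characters $\pm R_K^G\theta$, for $\theta\in\Irr(b_\kappa)$. The map $\pm R_K^G\theta\mapsto\theta^{N_G(D)}$ is an equivariant bijection onto the characters of the Brauer correspondent, and it divides $c$ by $q^{120}\sim1$. Since $\Out(G)$ is cyclic, $B$ is good.

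\smallskip
We now suppose that $\bL\neq\bG$. Then $\la$ is admissible. Indeed, if $\bM$ has a component of exceptional type, then this is $E_6$ or $E_7$, so $Z^\circ(\bK)$ has dimension at most 2. As $A$ is not cyclic, we are then in the second admissible case.

Let $\wt B'$ and $B'$ be the blocks of $\wt N$ and $N$ given by Lemma \ref{blocks}(ii). The block of $N_{\wt G}(\wt A)$ above $b_\kappa$ induces $\wt B'$, so $\wt D$ is a defect group of $\wt B'$. After conjugating $(\wt\bK,\kappa,\wt D)$ by $\wt L$, we may assume that $D$ is a defect group of $B'$. It is then a defect group of $B$, and $B'$ is the Brauer correspondent of $B$ in $N$. Since $\chi$ was arbitrary, every character in $\Irr_0(B)$ lies in a series $\cE(G,(\bL,\la'))$ with $\bl(\la')$ covered by $B'$.

The block $\bl(\tla)$ has the abelian defect group $\wt D\cap\wt L=\wt A$. By \cite{KM}, each of its characters lies over characters of $L$ of height 0. We can thus apply Proposition \ref{height} to each of them, with $\wt\bH=\wt\bL$. Up to conjugacy, we recover the same $\wt A$, $\wt\bK$, $b_\kappa$ and $\wt\bL$. Hence
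\begin{equation}\label{all}
\mbox{every character of $\bl(\tla)$ is $e$-cuspidal, and equals $\pm R_{\wt K}^{\wt L}\kappa'$ with $\kappa'\in\Irr(b_\kappa)$.}
\end{equation}
So every character $\la'$ in a block of $L$ covered by $B'$ is admissible, and Lemma \ref{blocks}(ii) applies to it. It gives $\cE(G,(\bL,\la'))\subset\Irr(B)$ and $\Irr(N\mid\la')\subset\Irr(B')$. The map $\Omega$ of Theorem \ref{comparison} preserves the $p$-part of $c$. It therefore restricts to an equivariant bijection $\Irr_0(B)\to\Irr_0(B')$.

It remains to obtain $\geq_b$. Let $\psi=\Omega(\chi)$, and take $Y$, $\tchi$ and $\tpsi$ as in Theorem \ref{comparison}(ii). We use Lemma \ref{delta} with $J=\wt G_\chi$. The quotient $Y/JC_Y(G)$ embeds in $E$, which has abelian Sylow subgroups. Choose $\nu\in\Lin$, of $p'$-order, which agrees with $\delta$ on $J\cap Y[B]$. By Lemma \ref{delta}(i), the block of $\wt N_\psi$ containing $\nu\cP'$ induces the block of $J$ containing $\cP$. Inducing further, and using Lemma \ref{blocks}(ii), we get
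$$\bl(\tchi)=\bl(\tpsi\nu)^{\wt G}=\bl(\tchi\nu).$$
So $\nu$ stabilizes $\bl(\tchi)$, its Brauer correspondent $\wt B'$, and the $\wt N$-orbit of $\bl(\tla)$.

By (\ref{all}) and \cite[Theorem 9.12]{CE}, $\bl(\tla)$ has exactly one character $\tla_0$ in a $p'$-series. Thus $\nu$ stabilizes the class of $(\wt\bL,\tla_0)$, and fixes the character $\tchi_0$ with label $\varphi=1$ in its series. This character belongs to $\bl(\tchi)$, so lies over some $\chi_0\in\Irr(B)$. As restriction is multiplicity-free, $\nu$ is trivial on $\wt G_{\chi_0}$, which contains $J\cap Y[B]$. Hence $\delta$ is trivial on $J\cap Y[B]$, as required.
\end{proof}

\section{Main Theorem}

For $p\in\{5,7\}$, let $\mathcal X_p$ be the set of those groups of order divisible by $p^2$ among the sporadic simple groups and
$${}^2F_4(2)',\qquad O_8^+(2),\qquad G_2(4),\qquad F_4(2),\qquad{}^2E_6(2).$$

\begin{theorem}\label{main}
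(i) If $p\geq11$, then every non-abelian simple group is good, and the Isaacs-Navarro Conjecture \ref{conj} holds for every $p$-block of every finite group.

(ii) If $p=5$ or $p=7$, then every non-abelian simple group outside $\mathcal X_p$ is good, and Conjecture \ref{conj} holds for every finite group which involves no member of $\mathcal X_p$.
\end{theorem}

\begin{proof}
By Theorem \ref{spath}, it suffices to consider a block $B$, with non-central defect group $D$, of the universal covering group $G$ of a simple group, which we take outside $\mathcal X_p$ if $p\leq7$.

If $D$ is cyclic, then S. Koshitani and Sp\"ath construct an equivariant bijection satisfying $\geq_b$ \cite{KS}. It matches the exceptional characters with the exceptional ones, so it satisfies the congruences, by the treatment of cyclic blocks in \cite{IN}. Suppose from now on that $D$ is not cyclic. This excludes the Suzuki groups and the groups ${}^2G_2$. Together with our hypothesis, it also excludes the Tits group and all groups with an exceptional Schur multiplier.

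If $G/Z(G)$ is sporadic, then $p\geq11$, and $G$ is $J_4$ or the Monster. Here $Z(G)$ and $\Out(G)$ are trivial, so the result follows from \cite{IN}.

Let $G$ be the double cover of an alternating group, of degree at least 10. It has index 2 in a double cover $\widehat G$ of the symmetric group, and Conjecture \ref{conj} holds for both $G$ and $\widehat G$ \cite{Gr}. We need an equivariant bijection, and may assume that $B$ is $\widehat G$-stable. For $k\in\mathbb F_p^\times$, consider the characters of height 0 with $c(\chi)_{p'}\equiv\pm k$. Let $x_k$ be the number of invariant ones in $B$, minus the number in its Brauer correspondent. Let $y_k$ be the same difference for orbits of length 2. The conjecture for $G$ and $\widehat G$ gives
$$x_k+2y_k=0\qquad\mbox{and}\qquad2x_{k/2}+y_k=0.$$
So $x_k=4x_{k/2}$ for all $k$, which forces $x_k=y_k=0$. Hence $B$ is good.

Let $G$ be of Lie type in characteristic $p$. Then $D$ is a Sylow subgroup, and there is an equivariant bijection $\chi\mapsto\psi$ satisfying $\geq_b$, with $M=N_G(D)$ \cite[Theorem 8.4]{Sp13}. The characters of $\wt G$ above $\chi$ are semisimple, so have degree $\pm1$ modulo $p$. The same holds for the characters of $N_{\wt G}(D)$ above $\psi$, whose degrees are products of factors $q^i-1$. Both restrictions are multiplicity-free, and they have the same number of constituents, by equivariance. So $\chi(1)\equiv\pm\psi(1)\pmod p$. Since $[G:M]\equiv1\pmod p$, the block $B$ is good.

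If $G$ is a Ree group ${}^2F_4$, then $D$ is an abelian Sylow subgroup, whose centralizer is a maximal torus $T$. Malle's bijection \cite[\S8]{Ma07} sends the constituents of $R_T^G\theta$ to the characters of $N_G(D)$ above $\theta$, and preserves degrees modulo $p$ up to sign. It can be chosen equivariant \cite{CS13}. It respects blocks by Lemma \ref{brauer}, whose proof also applies to this group (see also \cite{Ma14}). As $\Out(G)$ is cyclic, $B$ is good.

All the remaining groups are covered by Theorem \ref{lie}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bog} F. A. Bogomolov, The Brauer group of quotient spaces by linear group actions, Math. USSR-Izv. 30 (1988).

\bibitem{BM} C. Bonnaf\'e and J. Michel, Computational proof of the Mackey formula for $q>2$, J. Algebra 327 (2011).

\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, Generic blocks of finite reductive groups, Ast\'erisque 212 (1993).

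\bibitem{BMM2} M. Brou\'e, G. Malle and J. Michel, Towards spetses I, Transform. Groups 4 (1999).

\bibitem{CE94} M. Cabanes and M. Enguehard, On unipotent blocks and their ordinary characters, Invent. Math. 117 (1994).

\bibitem{CE} M. Cabanes and M. Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge University Press, 2004.

\bibitem{CS13} M. Cabanes and B. Sp\"ath, Equivariance and extendibility in finite reductive groups with connected center, Math. Z. 275 (2013).

\bibitem{CS} M. Cabanes and B. Sp\"ath, The McKay Conjecture on character degrees, arXiv:2410.20392.

\bibitem{Cot} S. Cotner, Modular functoriality for finite groups, arXiv:2609.17060.

\bibitem{Dade} E. C. Dade, Block extensions, Illinois J. Math. 17 (1973).

\bibitem{Di} F. Digne, Descente de Shintani et restriction des scalaires, J. London Math. Soc. 59 (1999).

\bibitem{DM} F. Digne and J. Michel, On Lusztig's parametrization of characters of finite groups of Lie type, Ast\'erisque 181--182 (1990).

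\bibitem{En} M. Enguehard, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, J. Algebra 230 (2000).

\bibitem{Fong} P. Fong, The Isaacs-Navarro conjecture for symmetric groups, J. Algebra 260 (2003).

\bibitem{FS} P. Fong and B. Srinivasan, The blocks of finite general linear and unitary groups, Invent. Math. 69 (1982).

\bibitem{Ge} M. Geck, Green functions and Glauberman degree-divisibility, Ann. of Math. 192 (2020).

\bibitem{GM} M. Geck and G. Malle, \emph{The character theory of finite groups of Lie type}, Cambridge University Press, 2020.

\bibitem{Gr} J.-B. Gramain, The Isaacs-Navarro Conjecture for covering groups of the symmetric and alternating groups in odd characteristic, J. Algebraic Combin. 34 (2011).

\bibitem{HT} B. Hartley and A. Turull, On characters of coprime operator groups and the Glauberman character correspondence, J. Reine Angew. Math. 451 (1994).

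\bibitem{Hu} X. Huang, The Brou\'e invariant of a Morita equivalence with an endopermutation source, arXiv:2610.06560.

\bibitem{Is} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.

\bibitem{IN} I. M. Isaacs and G. Navarro, New refinements of the McKay conjecture for arbitrary finite groups, Ann. of Math. 156 (2002).

\bibitem{KM} R. Kessar and G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, Ann. of Math. 178 (2013).

\bibitem{KS} S. Koshitani and B. Sp\"ath, The inductive Alperin-McKay and blockwise Alperin weight conditions for blocks with cyclic defect groups and odd primes, J. Group Theory 19 (2016).

\bibitem{Ma07} G. Malle, Height 0 characters of finite groups of Lie type, Represent. Theory 11 (2007).

\bibitem{Ma14} G. Malle, On the inductive Alperin-McKay and Alperin weight conjecture for groups with abelian Sylow subgroups, J. Algebra 397 (2014).

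\bibitem{Nath} R. Nath, The Isaacs-Navarro conjecture for the alternating groups, J. Algebra 321 (2009).

\bibitem{Nav} G. Navarro, \emph{Characters and blocks of finite groups}, Cambridge University Press, 1998.

\bibitem{NS} G. Navarro and B. Sp\"ath, On Brauer's height zero conjecture, J. Eur. Math. Soc. 16 (2014).

\bibitem{AWC} OpenAI, The Blockwise Alperin Weight Conjecture, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Ro} D. Rossi, Inductive local-global conditions and generalized Harish-Chandra theory, arXiv:2204.10301.

\bibitem{Ru1} L. Ruhstorfer, Quasi-isolated blocks and the Alperin-McKay conjecture, Forum Math. Sigma 10 (2022).

\bibitem{Ru2} L. Ruhstorfer, The Alperin-McKay and Brauer's height zero conjecture for the prime 2, Ann. of Math. 201 (2025).

\bibitem{Sp12} B. Sp\"ath, Inductive McKay condition in defining characteristic, Bull. London Math. Soc. 44 (2012).

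\bibitem{Sp13} B. Sp\"ath, A reduction theorem for the Alperin-McKay conjecture, J. Reine Angew. Math. 680 (2013).

\bibitem{Sp18} B. Sp\"ath, Reduction theorems for some global-local conjectures, in \emph{Local representation theory and simple groups}, European Mathematical Society, 2018.

\bibitem{St} R. P. Stanley, Relative invariants of finite groups generated by pseudoreflections, J. Algebra 49 (1977).

\end{thebibliography}

\end{document}
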